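# Blow-up for the defocusing O(N) wave equation in three space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing wave equation $\partial_t^2u-\Delta u+|u|^{p-1}u=0$ for $u:\mathbb R^{1+3}\to\mathbb R^N$ has solutions that blow up in finite time from smooth, compactly supported data, provided $N$ and the odd integer $p$ are large. For the power nonlinearity, blow-up was previously known only in four or more space dimensions. The relativistic Euler implosions used there cannot produce it in dimension three. We use a different mechanism: a cascade of converging spherical fronts, each created when the two preceding fronts together reach the steep wall of the potential. The proof is not computer-assisted.

## 1. Introduction

Consider
$$\partial_t^2u-\Delta u+|u|^{p-1}u=0,\qquad u:[0,T)\times\mathbb R^d\to\mathbb R^N,\tag{1.1}$$
with $p$ odd. The energy $\int\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}$ is conserved. For $d=3$ and $p\le5$, global regularity is classical [J, St, G]. Global regularity in the energy-supercritical range, which is $p>5$ for $d=3$, was posed as a problem by Bourgain [B].

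### Previous results

- Tao [T2] proved that for $d=3$ and $p>5$ there exists a positive potential on $\mathbb R^{40}$, homogeneous of degree $p+1$ outside a ball, whose wave system blows up. The potential is built to fit the solution, and the result does not apply to (1.1).
- Shao, Wei and Zhang constructed imploding solutions of the relativistic Euler equations [SWZ1], following work of Merle, Raphaël, Rodnianski and Szeftel on the Schrödinger equation [MRRS]. They deduced blow-up for (1.1) with $N=2$ when $d=4$, $p\ge29$ or $d\ge5$, $p\ge17$ [SWZ2]. Buckmaster and Chen [BC] treated $(d,p)=(4,7)$.
- For $N=1$, Cadiot, Ionescu and Palasek [CIP] gave a computer-assisted proof of blow-up for $p=3$, $d\ge9$, for $p=5$, $d\ge7$, and for $p=7$, $d\ge6$. Shao, Wei and Zhang [SWZ3] treated all $d\ge4$ with $p$ large.

The radial Euler mechanism requires $d-1>\ell+\sqrt\ell$, where $\ell=1+\frac4{p-1}$, so it fails for $d=3$; see [SWZ1, Lemma 2.1] and [SWZ3, Remark 1.3]. Smooth self-similar blow-up is also impossible in that dimension [T2, Proposition 2.2]. Three-dimensional blow-up is known for the defocusing Schrödinger equation [BCGS]. To our knowledge it was open for (1.1) for every $N$ and every $p>5$.

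### The result

**Theorem 1.** *There are $N_0$ and $p_0$ with the following property. Let $d=3$, let $N\ge N_0$, and let $p\ge p_0$ be odd. Then there are data in $C_c^\infty(\mathbb R^3;\mathbb R^N)^2$ whose smooth solution of (1.1) has a finite maximal time of existence $T$. The solution is bounded outside every neighbourhood of $(T,0)$, and*
$$\frac13\le\limsup_{t\uparrow T}\ (T-t)^{\frac2{p-1}}\sup_{|x|\le T-t}|u(t,x)|\le3 .$$

The numbers $N_0$ and $p_0$ are large and we do not compute them. The proof uses the vector structure. The real and complex scalar cases ($N=1,2$) in dimension three remain open.

### The mechanism

We take $u=f(t,|x|)Y(x/|x|)$, where $Y$ is a unit vector of spherical harmonics of large degree $l$. For large $p$ the nonlinearity is negligible where $|f|<1$ and acts as a reflecting wall at $|f|=1$. This picture comes from Tao's study of the limit $p\to\infty$ in one dimension [T1] and from the theory of a string hitting an obstacle [AP, BS]. At length scale $\theta$ the wall sits at height $\theta^{-2/(p-1)}$. A solution that reaches the wall at arbitrarily small scales is therefore unbounded.

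Our solution is essentially a sum of converging spherical fronts of alternating sign. Each is a free wave whose incoming radiation field is nearly a step. They reproduce as follows.

1. The centrifugal term disperses front $n-1$ into an oscillating wave that stays slightly below the wall.
2. Front $n$ lifts one crest of this wave to the wall.
3. The wall reverses a null derivative of the solution. This emits a much thinner front $n+1$, whose jump is twice that derivative.

The factor $2$ is a gain. Front $n$ also suffers a loss, because it disperses before the contact, and this loss depends on the height of front $n-1$. A two-parameter shooting argument keeps gain and loss in balance forever.

### Conventions

Put $a=2/(p-1)$. The constants $c,C$, and those implicit in $O$, $\lesssim$, $\asymp$, are absolute. Constants $c_l,C_l$ and those in $O_l$ depend only on $l$. No constant depends on the generation $n$. We first fix $l$ large, as in Lemma 2, and then take $p$ large in terms of $l$. Thus an error $O_l(p^{-c})$ is smaller than any fixed power of $1/l$.

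## 2. Equivariant waves

Let $P=P_l$ be the Legendre polynomial and $L=l(l+1)$. Let the components of $Y:S^2\to\mathbb R^{2l+1}$ be an orthogonal basis of real spherical harmonics of degree $l$ with equal norms. By the addition theorem we may normalize so that $|Y|\equiv1$. The maps $f(t,r)Y(x/r)$, $r=|x|$, are exactly the $SO(3)$-equivariant ones, so (1.1) preserves this form. Set
$$v=t+r,\qquad y=t-r,\qquad\rho=v-y=2r,\qquad W=\rho f .$$
Then (1.1) becomes
$$W_{vy}+L\rho^{-2}W=-F,\qquad F=\tfrac14\rho f^p.\tag{2.1}$$

For a locally bounded function $A$, define
$$\mathcal S[A](v,y)=\frac1\rho\int_y^vP(1-\xi)A(\sigma)\,d\sigma,\qquad\xi=\frac{v-\sigma}r\in[0,2].$$
By the Funk–Hecke formula, $\mathcal S[A]\,Y=\frac1{4\pi}\int_{S^2}A(t+x\cdot\omega)Y(\omega)\,d\omega$. This is a free wave on $\mathbb R^{1+3}$, and it is smooth if $A$ is. The operator $\mathcal S$ annihilates constants.

Kirchhoff's formula and the Funk–Hecke formula show that the retarded solution of $W_{vy}+L\rho^{-2}W=F$ is
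$$\mathcal G[F](v,y)=\int_y^v\!\!\int_{-\infty}^yP\Big(1-2\,\frac{v-v'}{v-y}\,\frac{y-y'}{v'-y'}\Big)F(v',y')\,dy'\,dv'.\tag{2.2}$$
Both fractions in (2.2) lie in $[0,1]$.

We use $|P|\le1$ and the classical bounds [Sz, Theorem 7.32.2]
$$|P^{(k)}(\zeta)|\lesssim\min\{l^{2k},\ l^{k-1/2}(1-\zeta^2)^{-k/2-1/4}\},\qquad0\le k\le3.\tag{2.3}$$
In particular the $L^1(-1,1)$ norms of $P,P',P'',P'''$ are $O(l^{-1/2})$, $O(l^{1/2})$, $O(l^2)$, $O(l^4)$ respectively.

Let $\|A\|$ denote the supremum of $|A|$ on $[y,v]$. Since $\xi_v=(2-\xi)/\rho$ and $\xi_y=\xi/\rho$, we get
$$|\mathcal S[A]|\lesssim\min\{l^{-1/2}\|A\|,\ \rho^{-1}\|A\|_{L^1}\},\qquad|\nabla_{v,y}(\rho\mathcal S[A])|\lesssim l^{1/2}\|A\|.\tag{2.4}$$
If $\rho\asymp1$ and $k\le3$, we also get
$$|\partial_y^k(\rho\mathcal S[A])|\lesssim l^{k-1/2}\|A\|\quad\text{if $A$ vanishes where }\xi>3/2,\tag{2.5}$$
$$|\nabla_{v,y}^k(\rho\mathcal S[A])|\lesssim l^6\|A\|_{L^1}\quad\text{if $A$ vanishes near $y$ and near $v$}.\tag{2.6}$$
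Finally,
$$\partial_v(\rho\mathcal S[A])=A(v)+\int_y^v\Gamma(v,\sigma)A(\sigma)\,d\sigma,\qquad\Gamma=-\frac{2-\xi}\rho P'(1-\xi),\tag{2.7}$$
and $\Gamma(v,v)=-L/\rho$.

## 3. The wave generated by a step

We have $\mathcal S[\mathbf 1_{\sigma>v_0}]=g((v-v_0)/r)$, where $g$ vanishes outside $[0,2]$ and, on $[0,2]$,
$$g(\xi)=\frac12\int_0^\xi P(1-\xi')\,d\xi'=\frac{\xi(2-\xi)}{2L}P'(1-\xi)=\frac{(P_{l-1}-P_{l+1})(1-\xi)}{2(2l+1)}.$$
Hence $\xi(2-\xi)g''+Lg=0$. By (2.3), applied also in degrees $l\pm1$,
$$|g(\xi)|\lesssim\min\{\xi,\ l^{-3/2}\xi^{1/4}\},\qquad\Big|\int_0^\xi g\Big|\lesssim l^{-5/2}.\tag{3.1}$$

Assume $l\equiv3\pmod4$. Then $g'(1)=0$. The identity $P_l'(0)=lP_{l-1}(0)$ and Stirling's formula give
$$E:=-g(1)=(2\pi)^{-1/2}l^{-3/2}(1+O(1/l))>0 .$$

Write $g(1+\sin\vartheta)=-E\sqrt{\cos\vartheta}\,w(\vartheta)$ and $\nu^2=L-\frac12$. Then
$$w''+\nu^2w=\tfrac34\tan^2\vartheta\;w,\qquad w(0)=1,\quad w'(0)=0 .$$
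By Duhamel's formula, for $|\vartheta|\le1$,
$$w=\cos\nu\vartheta+O(|\vartheta|^3/l),\qquad w'=-\nu\sin\nu\vartheta+O(|\vartheta|^3).\tag{3.2}$$
The function $g^2+\xi(2-\xi)g'^2/L$ has derivative $2(1-\xi)g'^2/L$. It equals $E^2$ at $\xi=1$ and $E^2(\cos1+O(1/l))$ at $\xi=1\pm\sin1$. Therefore
$$|g|\le E,\qquad|g(\xi)|\le0.8E\quad\text{if }|\xi-1|\ge\sin1.\tag{3.3}$$

Let $\xi_*$ be the least positive solution of $P(1-\xi)=\frac12$. The hypergeometric series gives
$$P(1-x/L)=\sum_k\frac{(-x/2)^k}{k!^2}\prod_{i<k}\Big(1-\frac{i(i+1)}L\Big)=J_0(\sqrt{2x})+O(1/L),$$
locally uniformly in $x\in\mathbb C$. So $L\xi_*=x_*+O(l^{-2})$ for an absolute constant $x_*>0$, and $P'(1-\xi_*)\asymp l^2$.

The function $P(1-\xi)$ is convex up to its first zero. Between $\xi_*$ and that zero it therefore lies above $1-\xi/(2\xi_*)$. Thus
$$g'(\xi_*)=\tfrac14,\qquad g'\asymp1\ \text{ on }(0,1.9\,\xi_*].\tag{3.4}$$

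The next lemma ensures that only one crest will touch the wall.

**Lemma 2.** *There are arbitrarily large $l\equiv3\pmod4$ and points $z_*=1+O(l^{-1/2})$ such that the following holds with $\lambda_*=\xi_*/z_*\asymp l^{-2}$.*

*(i) If $|z-z_*|\le l^{-2}$, then $g(z)=-E(1+O(1/l))$ and $|g'(z)|\lesssim E$.*

*(ii) Let $|\mu-1|+|\lambda/\lambda_*-1|\le l^{-3/4}$ and $H(z)=(\mu g(\lambda z)-g(z))/E$. Then, for $|z-1|\le\sin1$,*
$$H(z)\le H(z_*)-c\min\{l^2(z-z_*)^2,\ l^{-2}\}+Cl^{-5/2}.$$

*Proof.* We have $\xi_*/(2E)=c_0l^{-1/2}+O(l^{-3/2})$ for an absolute constant $c_0>0$. Along $l\equiv3\pmod4$, the sequence $c_0\sqrt l-c_0^2$ tends to infinity with increments $O(l^{-1/2})$. So for infinitely many such $l$ it equals $2\pi j+O(l^{-1/2})$ with $j\in\mathbb Z$. For these $l$ put $\vartheta_*=2\pi j/\nu$ and $z_*=1+\sin\vartheta_*$. Then
$$\vartheta_*(1+\vartheta_*)=\frac{\xi_*}{2E}+O(l^{-3/2}).\tag{3.5}$$
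Part (i) follows from (3.2) at $\vartheta_*$ and the bound $|g''|\lesssim l^2E$ near $1$.

For (ii), write $z=1+\sin\vartheta$ and $\Delta=\vartheta-\vartheta_*$. By (3.2),
$$H=\mathcal E(\vartheta)-\sqrt{\cos\vartheta}\,(1-\cos\nu\Delta)+O(|\vartheta|^3/l),\qquad\mathcal E=\sqrt{\cos\vartheta}+\frac\mu Eg(\lambda z).$$
The last term of $\mathcal E$ is $O(l^{-1/2})$ in $C^2$, so $\mathcal E''\le-c$. By (3.4) and (3.5),
$$\mathcal E'(\vartheta_*)=-\frac{\vartheta_*}2+\frac{\xi_*}{4E(1+\vartheta_*)}+O(l^{-5/4})=O(l^{-5/4}).$$
Also $|\vartheta|^3/l\lesssim l^{-5/2}+\Delta^2/l$. Hence
$$H(z)\le H(z_*)-c\,(\Delta^2+1-\cos\nu\Delta)+Cl^{-5/2},$$
which implies (ii). ∎

Fix such an $l$ and define
$$D_*=\frac1{g(\xi_*)-g(z_*)}\asymp l^{3/2},\qquad\Lambda=8EP'(1-\xi_*)\asymp l^{1/2}.$$
Since $g(\xi_*)\asymp l^{-2}$, we have
$$1-D_*E\asymp l^{-1/2}.\tag{3.6}$$
So a single step of height $D_*$ stays below the wall.

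## 4. Fronts and chains

Put $\eta=l^{-10}$ and $\kappa=19/20$. We write $[\,\cdot\,]_\kappa$ for the Hölder seminorm of exponent $\kappa$.

**Definition 3.** A *front of height $D$* is a function $B$ on $(-\infty,2]$ that vanishes for $s<-\frac14$, is continuous on $[-\frac14,2]$, and satisfies the following.

- **(F1)** $|B-m|\le l^{-1/5}$ for some nondecreasing $m\le D$ that vanishes for $s<-\frac14$.
- **(F2)** For some $|\beta|,|\gamma|\le l^{-1/5}$ and all $|s|\ge\eta$,
$$|B(s)-(D+\beta\sqrt s+\gamma s)\mathbf 1_{s>0}|\le l^{-1.55}.$$
- **(F3)** $[B]_\kappa\le l^{-1/5}$ on $[\frac12,2]$.

By (F1) and (F2),
$$B=D\,\mathbf 1_{s>0}+O(l^{-1/5})+O(D)\,\mathbf 1_{|s|<\eta}.\tag{4.1}$$

A *chain* is a sequence of functions
$$A_k(v)=(-1)^{k+1}\tau_k^{-a}B_k\Big(\frac{v-v_k}{\tau_k}\Big),\qquad0\le k\le n,$$
where $n\ge1$ and $B_k$ is a front of height $D_k=D_*(1+d_k)$. We require $v_0=-1$, $v_1=0$, $\tau_0=1$ and, with $\theta_k=v_k-v_{k-1}$,
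$$\tau_k=\lambda_*\theta_k,\qquad|\theta_k/\tau_{k-1}-1|\le l^{-3/4}\qquad(1\le k\le n).\tag{4.2}$$
Consecutive scales thus have ratio $\asymp l^{-2}$.

The symmetries $f\mapsto\pm\theta^af(t_0+\theta t,\theta r)$ of the equation move the $v_k$ and rescale the $\tau_k$, but leave the $B_k$ unchanged. We say that we use the *units of step $n$* when we have applied the symmetry that makes
$$v_{n-1}=-1,\qquad v_n=0,\qquad\tau_n=\lambda_*,$$
and gives $A_n$ the sign $+$. In these units $\tau_{n-1}=1+O(l^{-3/4})$. The factors $\tau_{n-1}^{-a}$ and $\tau_n^{-a}$ are then $1+O_l(1/p)$, and we absorb them into the error terms.

## 5. The first contact with the wall

**Proposition 4.** *Let $A_0,\dots,A_n$ be a chain with all $|d_k|\le l^{-3/2}$, in the units of step $n$. Put*
$$\Phi=\mathcal S[A_0+\dots+A_n],\qquad\psi^0=\rho(\Phi-1).$$
*There are an absolute constant $C_0$ and a point $(v_\circ,y_\circ)$, with $v_\circ=\lambda_*(1+O(1/l))$ and $\rho_\circ:=v_\circ-y_\circ=2+O(l^{-1/2})$, such that the following holds. Define*
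$$\tau=\lambda_*v_\circ\asymp l^{-4},\qquad s=\frac{v-v_\circ}\tau,\qquad y^\pm=y_\circ\pm C_0l^{-9/4},\qquad\alpha_\circ=\psi^0_v(v_\circ,y_\circ),$$
$$I=\{v:-\tfrac14\le s\le2\},\qquad J=[y^-,y^+],\qquad Z=I\times J,$$
$$\Sigma=\{-l\le y\le(1-l)v_\circ,\ \ y\le v\le\max I\}.$$

*(a) On the closure of $\Sigma\setminus Z$, for $\rho>0$, we have $-1+cl^{-1/2}\le\Phi\le1-cl^{-5/2}$.*

*(b) We have $\max_J\psi^0(v_\circ,\cdot)=0$. There are $K\asymp l^2$ and $\gamma_\circ=O(l^{-1/2})$ such that, for $|s|\le3$ and $y\in J$,*
$$\psi^0_y=-K(y-y_\circ)+O(l^{-1.6}),\tag{5.1}$$
$$\psi^0_v=\alpha_\circ+\gamma_\circ s-L\rho_\circ^{-1}(y-y_\circ)+O(l^{-2}),\tag{5.2}$$
$$\psi^0=\alpha_\circ\tau s\,(1+O(l^{-2}))-\tfrac K2(y-y_\circ)^2+O(l^{-1.6}|y-y_\circ|+l^{-5.2}).\tag{5.3}$$
*In the same range, $\psi^0(v,y^\pm)\le-l^{-5/2}$, and $[\psi^0_v]_\kappa\lesssim l^{-1/2}$ as a function of $s$.*

*(c) We have $2\alpha_\circ=D_*\big(1+\Lambda d_{n-1}+O(l^{-1.2})\big)$.*

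*The numbers $v_\circ,y_\circ,\alpha_\circ$ depend continuously on the $v_k$, the $d_k$, and the $B_k\in C[-\frac14,2]$.*

*Proof.* **Step 1: the size of $\Phi$.** We work where $-l\le y\le-l\lambda_*/2$ and $y<v\le2\lambda_*$.

Let $A^{\rm old}=\sum_{k\le n-2}A_k$. On $[-l,2\lambda_*]$ each of these fronts is evaluated at arguments $1+O(l^{-3/4})$. So (F3) gives $[A^{\rm old}]_\kappa\lesssim l^{-1/5-2\kappa}=l^{-2.1}$. Subtracting a constant and using (2.4),
$$|\mathcal S[A^{\rm old}]|\lesssim l^{-2.6}\rho^\kappa\lesssim l^{-1.6},\qquad|\nabla(\rho\mathcal S[A^{\rm old}])|\lesssim l^{-1.6}\rho^\kappa.\tag{5.4}$$

A monotone function is a superposition of steps. Hence (F1) and (2.4) give, for $k=n-1,n$,
$$|\mathcal S[A_k]|\le D_k\sup\{|g(\xi)|:\xi\le(v-v_k+\tau_k)/r\}+Cl^{-0.7}.\tag{5.5}$$

We distinguish three regions.

*The region $v<-\lambda_*/4$.* Here $\mathcal S[A_n]=0$. By (5.4), (5.5), (3.3) and (3.6), $|\Phi|\le1-cl^{-1/2}$.

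*The region $v\ge-\lambda_*/4$, $r\le\frac14$.* Here $r\gtrsim l\lambda_*$, so $|\mathcal S[A_n]|\lesssim l^{-1/4}$ by (5.5) and (3.1). On $[y,v]$, $A_{n-1}$ is constant up to $O(l^{-1/5})$. Thus $|\Phi|\lesssim l^{-1/4}$.

*The region $v\ge-\lambda_*/4$, $r\ge\frac14$.* Put
$$z=\frac{1+v}r,\qquad\lambda=\frac v{1+v}.$$
Use (4.1) and (2.4), taking the $L^1$ bound for $A_n$. This gives
$$\mathcal S[A_n]=D_ng(\lambda z)+O(l^{-2.2})=O(l^{-1/2}),\qquad\mathcal S[A_{n-1}]=-D_{n-1}g(z)+O(l^{-0.7}).$$
If $|z-1|\ge\sin1$, then $|\Phi|\le0.9$ by (3.3).

If $|z-1|\le\sin1$, then $r\asymp1$, and we use (F2) for $B_{n-1}$. Its square-root term contributes, up to sign,
$$\beta\int_0^2g\Big(z-\frac{\tau_{n-1}s'}r\Big)\frac{ds'}{2\sqrt{s'}}=O(l^{-1/5}\,l^{-2}).$$
To see this, split the integral at $s'=1/l$, integrate by parts on the second piece, and use (3.1). The linear term contributes $O(l^{-2.7})$ by (3.1). The remainder contributes $O(l^{-2.05})$ by (2.4). Thus
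$$\Phi=D_ng(\lambda z)-D_{n-1}g(z)+O(l^{-2.05}).\tag{5.6}$$
It remains to study the range in which (5.6) holds.

**Step 2: locating the contact.** Let $\hat\xi$ be the solution near $\xi_*$ of $D_ng(\hat\xi)-D_{n-1}g(z_*)=1$. This equation reads
$$g(\hat\xi)-g(\xi_*)=d_{n-1}g(z_*)-d_ng(\hat\xi).$$
By (3.4),
$$\hat\xi=\xi_*-4Ed_{n-1}+O(l^{-7/2})=\xi_*(1+O(1/l)).\tag{5.7}$$
Let $(\hat v,\hat y)$ be the point where $z=z_*$ and $\lambda=\hat\lambda:=\hat\xi/z_*$. Set $h=l^{-3.52}$ and restrict to $v\le\hat v+h$.

Then $\lambda z\le1.9\,\xi_*$. By (3.4), $D_ng(\lambda z)$ is nonnegative, and for $\lambda>0$ its $\lambda$-derivative is $\asymp l^{3/2}$. Nonnegativity gives the lower bound in (a).

Apply Lemma 2(ii) with $\hat\lambda$ and $\mu=D_n/D_{n-1}$. We obtain
$$\Phi\le1-c\min\{l^2(z-z_*)^2,l^{-2}\}-cl^{3/2}(\hat v-v)_++Cl^{3/2}(v-\hat v)_++Cl^{-2.05}.$$
Since $l^{3/2}h=l^{-2.02}$, it follows that
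$$\Phi\le1-cl^{-2.02}\qquad\text{if }v\le\hat v-h/2\ \text{ or }\ |y-\hat y|\ge l^{-2}/2.\tag{5.8}$$
On the other hand, (5.6) gives $\Phi>1$ at the point $v=\hat v+h/2$, $z=z_*$.

**Step 3: derivatives near the contact.** Consider the box $|v-\hat v|\le h$, $|y-\hat y|\le l^{-2}$. There $|z-z_*|\le l^{-2}$ and $v/r=\hat\xi+O(h)$.

For $\xi=(v-v_k)/r$ we have
$$\partial_v(\rho g(\xi))=g+(2-\xi)g',\qquad\partial_y^2(\rho g(\xi))=\xi^2g''/\rho .$$
Use these formulas, Lemma 2(i) and the equation for $g$ on the step parts of $A_{n-1}$ and $A_n$. Use (2.4)–(2.6) on the other parts in (4.1), and (5.4) on $A^{\rm old}$. With $\psi^1=\psi^0-\rho\mathcal S[A^{\rm old}]$, this gives
$$\psi^0_v=D_nP(1-\hat\xi)+O(l^{0.3})\asymp l^{3/2},\qquad-\psi^1_{yy}\asymp l^2,\qquad|\psi^1_{yyy}|\lesssim l^{2.3}.\tag{5.9}$$

The maximum of $\psi^0$ over $y$ in the box is therefore strictly increasing in $v$. Let $v_\circ$ be its zero. By Step 2, $|v_\circ-\hat v|\le h/2$.

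Let $y_\circ$ be the unique maximum point of $\psi^1(v_\circ,\cdot)$ in the box. By (5.4) and (5.8), $|y_\circ-\hat y|\le l^{-2}/2$. The continuity assertion follows from these unique characterizations and from (2.7).

By (5.7), $2P(1-\hat\xi)=1+\Lambda d_{n-1}+O(l^{-3/2})$. Together with (5.9), this proves (c).

Put $K=-\psi^1_{yy}(v_\circ,y_\circ)$. The free equation reads
$$\psi^0_{vy}=-L\rho^{-1}\Phi=O(l^2).\tag{5.10}$$
Taylor's formula, (5.9), (5.4) and (5.10) now give (5.1) at all points of the box with $|s|\le3$. Integrating in $y$ and using $\max\psi^0(v_\circ,\cdot)=0$, we get $\psi^0(v_\circ,y_\circ)=O(l^{-5.2})$. At the same points it follows that
$$\psi^0\le Cl^{-5/2}-cl^2(y-y_\circ)^2.$$
Fix $C_0$ so large that the right side is at most $-l^{-5/2}$ whenever $|y-y_\circ|\ge C_0l^{-9/4}$. For $s\le-\frac14$ in the box, (5.9) gives $\psi^0\le-cl^{-5/2}$. This completes the proof of (a).

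**Step 4: the dependence on $v$.** Let $A=\sum_kA_k-A^{\rm old}(0)$, so that $\|A\|\lesssim l^{3/2}$. By (F3), $[A]_\kappa\lesssim l^{-2.1}$ as a function of $s\in[-3,3]$.

Fix $y\in J$. By (2.7), $\psi^0_v+1=A+R$, where
$$R'=-L\rho^{-1}A+R_1,\qquad R_1=\int_y^v\Gamma_vA\,d\sigma .$$
By (2.3), $|R_1|\lesssim l^2\|A\|$ and $|R_1'|\lesssim l^4\|A\|$. So $|R'|\lesssim l^{7/2}$, and $R'$ varies by $O(l^{3/2})$ over $|s|\le3$.

Thus $R$ is $O(l^{-1/2})$-Lipschitz in $s$ and affine up to $O(l^{-5/2})$. This proves the Hölder bound, and it proves (5.2) at $y=y_\circ$. For the other $y\in J$, integrate (5.10), whose right side is $-L\rho_\circ^{-1}(1+O(l^{-9/4}))$. Finally, (5.3) follows by integrating (5.1) and (5.2). ∎

## 6. The collision

We keep the notation of Proposition 4.

**Proposition 5.** *Let $W$ be a smooth solution of (2.1) on $Z$. The nonlinearity may be modified where $|f|>2$. Suppose that on $Z$*
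$$W=\rho\Phi+\widetilde W+X,\qquad X=-\mathcal G[F\mathbf 1_Z],\qquad|\widetilde W|+|\widetilde W_v|+|\widetilde W_{vv}|\le p^{-2}.$$
*Then $f=1+O(l^{-5/2})$ on $Z$, and $-Cl^{-3/2}\le X/\rho\le0$ on $\Sigma$. Moreover, there is a front $B$ of height $2\alpha_\circ$ such that*
$$X=\rho\,\mathcal S[A],\qquad A(v)=-\tau^{-a}B(s),\qquad\text{for }y\ge y^+,\ v\le\max I.$$

*Proof.* On $Z$ put
$$\psi=W-\rho,\qquad Q(v,y)=\int_{y^-}^yF(v,y')\,dy',\qquad q(v)=Q(v,y^+),\qquad\alpha=\psi_v+Q.$$
The equation for $X$ gives
$$X_v=-Q-\int_{y^-}^yL\rho^{-2}X\,dy'.\tag{6.1}$$

**Step 1: a logistic equation.** We use a continuity argument in $v$, with hypotheses $\frac12\le f\le2$ and $Q\le3\alpha_\circ$. At $s=-\frac14$ we have $X=0$. By Proposition 4, $1-f\asymp l^{-5/2}$ there, so $Q\le e^{-c_lp}$.

Points of $\Sigma$ with $v\in I$ have $\rho\gtrsim1/l$. For sources in $Z$, the argument of $P$ in (2.2) is then $1-O(l^{-3})$, so the kernel lies in $[\frac12,1]$. Hence
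$$0\le-X\lesssim l^{-5/2},\qquad\text{and on }Z,\qquad-X(v,y)\le\int_{\min I}^vQ(v',y)\,dv'.\tag{6.2}$$
Thus $|\psi|\lesssim l^{-5/2}$ on $Z$, which improves the hypothesis on $f$.

The integral in (6.1) and its $s$-derivative are $O(l^{-11/4})$. Also $\alpha_y=-L\rho^{-2}W$. So
$$\alpha=\psi^0_v+O(l^{-11/4})=\alpha_\circ+O(l^{-1/4}),\qquad|\alpha_y|\lesssim l^2,\qquad[\alpha]_\kappa\lesssim l^{-1/2}\ \text{in }s.\tag{6.3}$$

Differentiate $F=\frac14\rho^{1-p}W^p$ in $v$ and use $F=Q_y$. This gives the exact identity
$$Q_v(v,y)=\int_{y^-}^y\frac pW\Big(\alpha-Q-\frac\psi\rho+\frac fp\Big)Q_y\,dy'.\tag{6.4}$$
Since $Q_y\ge0$ and $W=\rho_\circ+O(l^{-9/4})$, we obtain
$$Q_v=\frac{pQ}{2\rho_\circ}\big(2\alpha_\circ-Q+O(l^{-1/4})\big).\tag{6.5}$$

So there are levels $q_\pm=2\alpha_\circ\pm Cl^{-1/4}$ with the following properties. The function $Q(\cdot,y)$ never exceeds $q_+$. It is nondecreasing while below $q_-$, and once it reaches $q_-$ it does not fall below that level. This closes the continuity argument, and (6.2) gives the stated bound on $X/\rho$. Moreover,
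$$m:=\min\{q,q_-\}\ \text{ is nondecreasing},\qquad|q-m|\lesssim l^{-1/4}.\tag{6.6}$$

**Step 2: localization of the force.** Put $\delta=p^{-0.99}$. For $y\in J$, let $v^*(y)$ be the first $v$ with $|s|\le3$ at which $\max_{y^-\le y'\le y}\psi^0(v,y')=0$. Put $v^*(y)=\infty$ if there is none. Then $v^*\ge v_\circ=v^*(y^+)$. We claim that on $Z$
$$\psi\le3\alpha_\circ\delta,\qquad\text{and}\qquad\psi\le-\delta\ \text{ if }|v-v^*(y)|\ge10\delta.\tag{6.7}$$

For $v\le v^*+2\delta$ this follows from $\psi\le\psi^0+p^{-2}$ and (5.2). For later $v\in I$, we first show that
$$Q(v^*+\delta,y)\ge1/p.$$
Suppose not. By Step 1, $Q(v,y)<1/p$ for all $v\le v^*+\delta$. By (6.2), $|X(v^*+\delta,y')|\le1/p$ for all $y'\le y$.

Choose $y_1\le y$ with $\psi^0(v^*,y_1)=0$. By Proposition 4(b), $y_1-y^-\ge c_l$, and $\psi^0(v^*+\delta,\cdot)\ge\delta$ on $[y_1-c_l\delta,y_1]$. On this interval $\psi>0$, so $F\ge\frac14$. Then $Q(v^*+\delta,y)\ge c_l\delta>1/p$, a contradiction.

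By (6.5), $(\log Q)_v\ge p$ while $Q\le\frac74\alpha_\circ$. Since $p\delta\gg\log p$, we get $Q\ge\frac74\alpha_\circ$ for $v\ge v^*+2\delta$. For these $v$ we have $\psi_v=\alpha-Q\le-\alpha_\circ/2$, and (6.7) follows.

Where $\psi\le-\delta$ we have $F\le e^{-p\delta/3}\le p^{-10}$. In particular,
$$q\le p^{-10}\ \text{ for }s\le-\eta,\qquad q\ge\tfrac74\alpha_\circ\ \text{ for }s\ge\eta/2.\tag{6.8}$$

**Step 3: the shape of $q$.** For $0<s\le3$, let $y^*(v)$ be the first zero of $\psi^0(v,\cdot)$ in $J$. It precedes every maximum point of $\psi^0(v,\cdot)$, and by (5.1) these lie at $y_\circ+O(l^{-3.6})$. So (5.3) yields
$$y^*=y_\circ-\sqrt{2\alpha_\circ\tau s/K}+O(l^{-3.6}).\tag{6.9}$$
For $s\ge\frac15$ we have $\psi^0_y\asymp l^{-1/4}$ at $y^*$. The implicit function theorem then gives $|dy^*/ds|\lesssim l^{-9/4}$.

Put $\alpha^*=\alpha(v,y^*(v))$. By (5.2), (6.3) and (6.9), there is $\beta_\circ=O(l^{-1/4})$ such that
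$$\alpha^*=\alpha_\circ+\beta_\circ\sqrt s+\gamma_\circ s+O(l^{-1.6}),\qquad[\alpha^*]_\kappa\lesssim l^{-1/4}\ \text{ on }\tfrac14\le s\le2.\tag{6.10}$$

Fix $v$ with $s\ge\eta/2$. By (6.7), every $y$ with $\psi(v,y)>-\delta$ satisfies
$$|\psi|\le C_l\delta,\qquad y^*(v+10\delta)\le y\le y^*(v-10\delta).$$
For such $y$ we have $|y-y^*(v)|\lesssim l^{-3.6}$. If $s\ge\frac14$, we even have $|y-y^*(v)|\le C_l\delta$. For all other $y$, $F\le p^{-10}$.

We may therefore replace $\alpha$ by $\alpha^*$ and $W$ by $v-y^*$ in (6.4). Using $|\alpha_y|\lesssim l^2$ and (6.8), we obtain
$$\frac{dq}{ds}=b\,(2\alpha^*+e-q),\qquad b=\frac{p\tau q}{2(v-y^*)}\asymp b_\circ:=p\tau\alpha_\circ.\tag{6.11}$$
Here $|e|\lesssim l^{-1.6}$ for $s\ge\eta/2$, and $|e|\le C_l\delta$ for $s\ge\frac14$.

Solve (6.11) by variation of constants from a point $s_0$. Up to an error $O_l(e^{-cb_\circ(s-s_0)})$, $q(s)$ is an average of $(2\alpha^*+e)(s')$ over $s'\in[s_0,s]$ with a weight $\lesssim b_\circ e^{-cb_\circ(s-s')}$. Taking $s_0=\eta/2$ and $p$ large gives
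$$q=2\alpha_\circ+2\beta_\circ\sqrt s+2\gamma_\circ s+O(l^{-1.6})\qquad(s\ge\eta).\tag{6.12}$$

Now take $s_0=\frac14$ and note that $\delta\ll p^{-\kappa}$. For $s\ge\frac12$ we get
$$|q-2\alpha^*|\lesssim l^{-1/4}b_\circ^{-\kappa},\qquad|dq/ds|\lesssim l^{-1/4}b_\circ^{1-\kappa}.$$
Use the first bound and (6.10) for increments longer than $1/b_\circ$, and the second bound for shorter ones. This gives
$$[q]_\kappa\lesssim l^{-1/4}\qquad\text{on }\tfrac12\le s\le2.\tag{6.13}$$

**Step 4: the emitted front.** Let $A$ vanish to the left of $I$. On $I$, let it solve the Volterra equation
$$A(v)+\int_{\min I}^v\Gamma(v,\sigma)A(\sigma)\,d\sigma=X_v(v,y^+),$$
with $\Gamma$ as in (2.7) at $y=y^+$. Here $\Gamma=-L\rho_\circ^{-1}(1+O(l^{-2}))$ and $|\Gamma_v|\lesssim l^4$. The integral operator thus has norm $O(l^{-2})$.

By (6.1), (6.8) and (6.12),
$$-A=q+2L\rho_\circ^{-1}\alpha_\circ\tau\,s_++O(l^{-9/4}).$$
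The coefficient of $s_+$ is $O(l^{-1/2})$. Differentiating the integral terms shows that $A+q$ is $O(l^{-1/2})$-Lipschitz in $s$.

Recall that $\tau^a=1+O_l(1/p)$, and that $l$ is so large that $Cl^{-1/4}\le l^{-1/5}$ and $Cl^{-1.6}\le l^{-1.55}$. So $B=-\tau^aA$ is a front of height $2\alpha_\circ$. Indeed, (F1) follows from (6.6), (F2) from (6.8) and (6.12), and (F3) from (6.13).

Finally, $X-\rho\mathcal S[A]$ vanishes for $v\le\min I$ and, by (2.7), on $y=y^+$. For $y>y^+$ both terms represent free waves. Hence
$$\mathbf 1_{y>y^+}\,(X/\rho-\mathcal S[A])\,Y$$
solves the free wave equation in distributions on $\{t+|x|<\max I\}$. It vanishes in the far past, so it is zero. ∎

## 7. The cascade

### The initial data

Fix a smooth nondecreasing function $\phi$ with $\phi=0$ on $(-\infty,-\eta]$ and $\phi=1$ on $[\eta,\infty)$. For parameters $|d_0|,|d_1|\le l^{-3/2}$, the fronts $B_k=D_*(1+d_k)\phi$, $k=0,1$, define a chain $A_0,A_1$ of smooth functions on $\mathbb R$.

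Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ for $t\le-3$ and $\chi=1$ for $t\ge-2$. We solve
$$\partial_t^2u-\Delta u+\chi(t)|u|^{p-1}u=0,\qquad u=\mathcal S[A_0+A_1]\,Y\ \text{ for }t\le-3.\tag{7.1}$$
This is (1.1) for $t\ge-2$. From now on $F$ includes the factor $\chi$. All collisions will take place at times $t>-2$.

To avoid questions of existence, multiply the nonlinearity by a smooth, compactly supported function of $|u|^2$ that equals $1$ for $|u|\le M$. The truncated problem has a global smooth solution, which depends continuously on $(d_0,d_1)$.

For any fixed number $n$ of steps, take $M\ge4(2/\lambda_*)^{na}$. The estimates below show that $|u|<M$ on the support of $\chi$ in the region considered, and that region contains its own causal past. So the solution there satisfies (7.1) and does not depend on $M$.

### The induction

For a chain $A_0,\dots,A_n$, write $I_k$ and $Z_k\subset\Sigma_k$ for the sets that Proposition 4 attaches to $A_0,\dots,A_k$.

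Let $(\mathrm H_n)$ be the following statement: *$A_0,A_1$ extend to a chain $A_0,\dots,A_n$ with $|d_k|\le l^{-3/2}$ for $k<n$, and for each $1\le k<n$ the following hold in the units of step $k$.*

1. *We have $v_{k+1}=v_\circ$ and $D_{k+1}=2\alpha_\circ$. Also $-\mathcal G[F\mathbf 1_{Z_k}]=\rho\mathcal S[A_{k+1}]$ for $y\ge y^+$, $v\le\max I_k$.*
2. *On $Z_k$ we have $\frac12\le f\le2$.*
3. *On $\Sigma_k\setminus Z_k$ we have $|f|\le1-l^{-3}$ and $|W_v|\le p^2$.*

The statement $(\mathrm H_1)$ holds trivially.

**Proposition 6.** *If $(\mathrm H_n)$ holds and $|d_n|\le l^{-3/2}$, then $(\mathrm H_{n+1})$ holds, and*
$$d_{n+1}=\Lambda d_{n-1}+O(l^{-1.2}).\tag{7.2}$$
*The quantities $v_{n+1}$, $d_{n+1}$ and $B_{n+1}$ depend continuously on $(d_0,d_1)$ where they are defined.*

*Proof.* Use the units of step $n$, and set $v_{n+1}=v_\circ$. This choice satisfies (4.2).

The strips are
$$\Sigma_k=\{v_k-l\theta_k\le y\le v_{k+1}-l\theta_{k+1},\ \ y\le v\le\max I_k\}.$$
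Consecutive strips are adjacent, and $I_{k+1}$ lies in the interior of $I_k$. Before $\Sigma_1$ we have $\chi=0$. So every source in the past of $\Sigma_n$ lies in $\Sigma_1\cup\dots\cup\Sigma_n$.

Let $\widetilde F$ equal $F$ off $Z_1\cup\dots\cup Z_n$ and $0$ on it. By Duhamel's formula and item 1, on $\Sigma_n$ we have
$$W=\rho\Phi+X+\widetilde W,\qquad X=-\mathcal G[F\mathbf 1_{Z_n}],\qquad\widetilde W=-\mathcal G[\widetilde F].\tag{7.3}$$

**The remainder.** In the units of step $k$, the bound $|f|\le1-l^{-3}$ in $\Sigma_k$ implies $|F|\le p^{-10}$. If also $|W_v|\le p^2$, then $|F_v|\le p^{-10}$, because $\rho f_v=W_v-f$.

In the present units these two bounds are multiplied by $\theta_k^{-a-1}$ and $\theta_k^{-a-2}$ respectively. The strip $\Sigma_k$ has width at most $l\theta_k$ in $y$. Since $\theta_k\ge2^{n-k}$,
$$\sum_{k\le n}\theta_k^{-a}\lesssim p.\tag{7.4}$$

The first two $v$-derivatives of the argument of $P$ in (2.2) are $O(\rho^{-1})$ and $O(\rho^{-2})$. Therefore
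$$\frac{|\widetilde W|}\rho+|\widetilde W_v|\le C_l\sup_{v'}\int|\widetilde F(v',y')|\,dy'\le C_lp^{-9}.\tag{7.5}$$
This holds at any point of $\Sigma_n$ such that $|f|\le1-l^{-3}$ on the part of $\Sigma_n\setminus Z_n$ in its past.

Suppose that in addition $|W_v|\le p^2$ on that part, and that the point lies in $Z_n$. Then $\rho\asymp1$, and each $\widetilde F(\cdot,y')$ is smooth on $I_n$. Differentiating once more gives
$$|\widetilde W_{vv}|\le\int|\widetilde F_v(v,y')|\,dy'+C_lp^{-9}\le C_lp^{-9}.\tag{7.6}$$

**Before the collision.** On the part of $\Sigma_n$ where $y\le y^-$ or $v\le\min I_n$, we have $X=0$. Use a continuity argument in $y$. As long as $|f|\le1-l^{-3}$, (7.3), (7.5) and Proposition 4(a) give the stronger bound $|f|\le1-cl^{-5/2}$. So this bound holds on the whole part.

By (7.4), $\sum_k\|A_k\|\le C_lp$. Hence (2.4) and (7.5) give $|W_v|\le C_lp\le p^2$ there.

**The collision.** By (7.5) and (7.6), Proposition 5 applies on $Z_n$. It gives the front $A_{n+1}$ and items 1 and 2 for $k=n$. Proposition 4(c) gives (7.2).

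**After the collision.** On the rest of $\Sigma_n$ we have $-Cl^{-3/2}\le X/\rho\le0$. So Proposition 4(a) gives
$$|\Phi+X/\rho|\le1-cl^{-5/2}.$$
The same continuity argument proves the bound on $f$. The bound on $W_v$ follows as before, since now $X=\rho\mathcal S[A_{n+1}]$.

Continuity in the parameters follows by induction. It uses Proposition 4 and the continuous dependence of the truncated solution and of the Volterra equation that defines $A_{n+1}$. ∎

## 8. Proof of Theorem 1

### Choice of the parameters

Let $U_1$ be the open square $|d_0|,|d_1|<l^{-3/2}$, and define inductively
$$U_{n+1}=\{(d_0,d_1)\in U_n:|d_{n+1}|<l^{-3/2}\}.$$
By Proposition 6, $d_{n+1}$ is defined and continuous on $\overline{U_n}$. So each $U_n$ is open. We claim that the Brouwer degree satisfies
$$\deg\big((d_{n-1},d_n),U_n,0\big)=\pm1.$$

For $n=1$ the map is the identity. Assume the claim for $n$, and consider on $\overline{U_n}$ the homotopy
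$$\big((1-\mu)d_{n-1}+\mu\Lambda^{-1}d_{n+1},\ d_n\big),\qquad0\le\mu\le1.$$
At a zero we have $d_n=0$ and, by (7.2), $d_{n-1}=O(l^{-1.7})$. For $k\le n-2$, (7.2) gives
$$|d_k|\le\Lambda^{-1}\big(|d_{k+2}|+Cl^{-1.2}\big)=O(l^{-1.7}).$$
So every zero lies in $U_n$, and the degree is constant along the homotopy. At $\mu=1$ all zeros lie in $U_{n+1}$. Excision, followed by a linear change of coordinates in the target, proves the claim for $n+1$.

The compact sets $\overline{U_n}$ are therefore nonempty and nested. Choose $(d_0,d_1)$ in their intersection. Then $(\mathrm H_n)$ holds for every $n$.

### The singularity

Return to the original units. By (4.2), $\theta_n\to0$ geometrically, and $v_n$ increases to a limit $T$ that lies in every $I_n$. The strips $\Sigma_n$ cover the cone
$$\mathcal C=\{-2\le t<T,\ |x|\le T-t\}.$$
Hence $u$ is a smooth solution of (1.1) on $\mathcal C$.

On $\Sigma_n\cap\mathcal C$ we have $|u|\le2\theta_n^{-a}$ and $T-t\le(l+1)\theta_n$. So, for $p$ large,
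$$(T-t)^a|u|\le2(l+1)^a\le3\qquad\text{on }\mathcal C.$$

The contact point $(v_\circ,y_\circ)$ of step $n$ lies in $Z_n\cap\mathcal C$. There $|u|\ge\frac12\theta_n^{-a}$ and $T-t\ge\frac12\theta_n$, so $(T-t)^a|u|\ge\frac13$. These points converge to $(T,0)$.

### Compactly supported data

Take the Cauchy data at $t=-2$ of a truncated solution with $M$ large. Multiply them by a smooth, compactly supported radial cutoff equal to $1$ for $|x|\le T+3$. By finite speed of propagation, the maximal smooth solution of (1.1) with these data agrees with $u$ in $\mathcal C$ as long as it exists. Its maximal time is therefore at most $T$.

We conclude as in [CIP]. This solution is equivariant, so conservation of energy and the radial Sobolev inequality bound it by a constant times $|x|^{-1/2}$. Together with the bound in $\mathcal C$, this shows that it is bounded outside every neighbourhood of $(T,0)$. A smooth solution can be continued as long as it stays bounded, so the maximal time is exactly $T$.

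Translating time by $2$ proves the theorem for $N=N_0:=2l+1$. For larger $N$, set the additional components equal to zero. ∎

## References

[AP] L. Amerio, G. Prouse, *Study of the motion of a string vibrating against an obstacle*, Rend. Mat. 8 (1975), 563–585.

[B] J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000), 32–56.

[BC] T. Buckmaster, J. Chen, *Blowup for the defocusing septic complex-valued nonlinear wave equation in $\mathbb R^{4+1}$*, arXiv:2410.15619.

[BCGS] Buck, Carballeira, Gómez-Serrano, Shi, *Blow-up for energy supercritical defocusing nonlinear Schrödinger equations in dimensions three, four and five*, arXiv:2609.23685.

[BS] A. Bamberger, M. Schatzman, *New results on the vibrating string with a continuous obstacle*, SIAM J. Math. Anal. 14 (1983), 560–595.

[CIP] M. Cadiot, A. D. Ionescu, S. Palasek, *Finite-time blow-up for the real-valued defocusing energy-supercritical NLW*, arXiv:2610.06678.

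[G] M. Grillakis, *Regularity and asymptotic behavior of the wave equation with a critical nonlinearity*, Ann. of Math. 132 (1990), 485–509.

[J] K. Jörgens, *Das Anfangswertproblem im Großen für eine Klasse nichtlinearer Wellengleichungen*, Math. Z. 77 (1961), 295–308.

[MRRS] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022), 247–413.

[St] M. Struwe, *Globally regular solutions to the $u^5$ Klein–Gordon equation*, Ann. Scuola Norm. Sup. Pisa 15 (1988), 495–513.

[SWZ1] F. Shao, D. Wei, Z. Zhang, *Self-similar imploding solutions of the relativistic Euler equations*, arXiv:2403.11471.

[SWZ2] F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear wave equation*, arXiv:2405.19674.

[SWZ3] F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear scalar wave equation*, arXiv:2610.19757.

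[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.

[T1] T. Tao, *The high exponent limit $p\to\infty$ for the one-dimensional nonlinear wave equation*, arXiv:0901.3548.

[T2] T. Tao, *Finite-time blowup for a supercritical defocusing nonlinear wave system*, Anal. PDE 9 (2016), 1999–2030.
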